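\documentclass[reqno,12pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb}

\newcommand{\C}{\ensuremath{\mathbb{C}}}
\newcommand{\R}{\ensuremath{\mathbb{R}}}
\newcommand{\tM}{\widetilde{M}}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Real hypersurfaces with constant principal curvatures]
{Real hypersurfaces\\ with constant principal curvatures\\
in complex projective spaces of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

\'Elie Cartan proved in \cite{Ca38} that a connected hypersurface with constant principal curvatures in a real hyperbolic space has at most two distinct principal curvatures and lies in an orbit of a group of isometries. In spheres there are inhomogeneous examples, but M\"unzner \cite{Mu80} showed that the number $g$ of distinct principal curvatures is $1$, $2$, $3$, $4$ or $6$. This suggests two questions about real hypersurfaces with constant principal curvatures in complex space forms. Is $g$ bounded independently of the dimension? Are such hypersurfaces open parts of homogeneous ones? Berndt and D\'\i az-Ramos proved homogeneity in $\C H^2$ \cite{BD07}, and in $\C H^n$ when $g\leq 3$ \cite{BD06}.

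We consider these questions in the complex projective space $\C P^n$. Takagi \cite{Ta73} classified its homogeneous real hypersurfaces. They have $g\in\{2,3,5\}$ and are Hopf hypersurfaces, which means that $J\xi$ is a principal curvature vector for a unit normal $\xi$. Constant principal curvatures are known to imply homogeneity if $g\leq 3$ (Takagi \cite{Ta75}, and Wang \cite{Wa83} for $n=2$), if the hypersurface is Hopf (Kimura \cite{Ki86}), or if it is isoparametric (see \cite{Wa82,GTY15}). D\'\i az-Ramos and Dom\'\i nguez-V\'azquez \cite{DD11} showed that $J\xi$ cannot have nontrivial projections onto exactly two principal curvature spaces. As far as we know, neither question has been settled in any $\C P^n$ with $n\geq 3$ beyond the trivial bound $g\leq 2n-1$.

The preimage of the hypersurface under the Hopf map has constant mean curvature and constant scalar curvature. Its principal curvatures, however, depend on the position of $J\xi$ relative to the principal curvature spaces, so M\"unzner's theory does not apply to it. This is why Ge, Tang and Yan \cite{GTY15} relate the problem to Chern's conjecture. Here we solve the problem in all but finitely many dimensions. No completeness is assumed, and there is no condition on $g$ or on $J\xi$.

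\begin{theorem}\label{main}
There is an integer $n_0$ with the following property. A connected real hypersurface in $\C P^n$, $n\geq n_0$, has constant principal curvatures if and only if it is an open part of a homogeneous hypersurface, that is, of a tube around
\begin{itemize}
\item[(i)] a totally geodesic $\C P^k\subset\C P^n$, $0\leq k\leq n-1$, or
\item[(ii)] the complex quadric $Q^{n-1}\subset\C P^n$, or
\item[(iii)] the Segre embedding $\C P^1\times\C P^{(n-1)/2}\subset\C P^n$, with $n$ odd.
\end{itemize}
\end{theorem}

Since $g\leq 2n-1$, the first question is answered for all dimensions at once.

\begin{corollary}
There is a constant $g_0$ such that, for every $n$, a real hypersurface with constant principal curvatures in $\C P^n$ has at most $g_0$ distinct principal curvatures.
\end{corollary}

Our proof gives no explicit value of $n_0$, and it does not complete the classification for $3\leq n<n_0$.

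The argument uses only the largest and the smallest principal curvature. If one of them is multiple, a reflection in a focal submanifold, as in \cite{Mu80}, shows in every dimension that the hypersurface is isoparametric. If both are simple, we prove that the nearest focal points on the two sides approach each other as $n\to\infty$. For this we use Simons' identity \cite{Si68} and a passage to a parallel hypersurface across a gap in the spectrum, a device found in the work of Smyth and Xavier \cite{SX87}. A rigidity argument of John \cite{Jo68} then shows that the preimage in the sphere is approximately a tube on both sides. These tubes need not close up, but the error is so small that we still obtain a decomposition of the sphere of the kind studied by M\"unzner. A theorem of Grove and Halperin \cite{GH87} then bounds the dimension.

\section{Preliminaries}

Let $\C P^n$, $n\geq 2$, have constant holomorphic sectional curvature $4$, and put $m=2n-1$. Let $M$ be a connected immersed real hypersurface with unit normal field $\xi$, shape operator $S$, and constant principal curvatures
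\[
\lambda_1\geq\dots\geq\lambda_m,\qquad \lambda_j=\cot t_j,\quad t_j\in(0,\pi).
\]
We write $U=-J\xi$ and denote by $\phi X$ the tangential part of $JX$. Then $\nabla_XU=\phi SX$, and the Codazzi equation is
\begin{equation}\label{codazzi}
(\nabla_XS)Y-(\nabla_YS)X=\langle X,U\rangle\phi Y-\langle Y,U\rangle\phi X-2\langle\phi X,Y\rangle U;
\end{equation}
see \cite{NR97}. In particular $S\neq 0$.

Let $\tM\to S^{2n+1}\subset\C^{n+1}$ be the preimage of $M$ under the Hopf map, with position vector $z$. We use the same letters for vector fields on $M$ and their horizontal lifts, so that $U=-i\xi$. We put $V=iz$ and extend $S$ by $SV=0$. The shape operator of $\tM$ is
\[
h=S+B,\qquad B=U\otimes V+V\otimes U.
\]
Thus $\tr h=\tr S$ and $\tr h^2=\tr S^2+2$ are constant. We write the eigenvalues of $h$ as $\cot\theta_j$ with $0<\theta_1\leq\dots\leq\theta_{m+1}<\pi$. Since $S$ is the compression of $h$ to $V^\perp$ and $B$ has norm one, we have
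\begin{equation}\label{interlace}
\theta_j\leq t_j\leq\theta_{j+1},\qquad \cot\theta_j\leq\max\{\lambda_j,0\}+1\qquad(1\leq j\leq m).
\end{equation}
Moreover $\theta_1<\pi/2<\theta_{m+1}$, because $\langle hV,V\rangle=0$ and $hV\neq0$.

For $s\in\R$ let $\Phi_s=\cos s\,z+\sin s\,\xi$, so that $d\Phi_s=\cos s-\sin s\,h$. The numbers in $\theta_j(x)+\pi\mathbb{Z}$ are the \emph{focal values} at $x$, and we count them with multiplicity. Diagonalizing $h$ and differentiating $\langle\Phi_{s'},d\Phi_s\rangle=0$ gives

\begin{lemma}\label{index}
Let $0<|s-s'|<\pi$. The index of the quadratic form $\langle d\Phi_sX,d\Phi_{s'}X\rangle$ on $T_x\tM$ is the number of focal values at $x$ strictly between $s$ and $s'$. If $p=\Phi_{s'}(x)$, then $x$ is a critical point of the spherical distance $d(p,\Phi_s(\cdot))$, and the Hessian at $x$ is a positive multiple of this form.
\end{lemma}

If $\Phi_s$ is an immersion, every critical point with value in $(0,\pi)$ arises in this way. The next result allows us to use global arguments.

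\begin{proposition}\label{complete}
$M$ is real analytic and extends to a complete immersed hypersurface with the same principal curvatures. Every sequence of germs of hypersurfaces with these principal curvatures has a subsequence that converges smoothly, on a ball of fixed radius, to another such germ.
\end{proposition}

\begin{proof}
As $\tr h$ is constant, Simons' identity expresses $\Delta h$ as a polynomial in $h$. Hence $\Delta\nabla^jh$ is a polynomial in $h,\dots,\nabla^jh$. As $|h|^2$ is constant, $|\nabla h|^2=-\langle h,\Delta h\rangle$. Applying $\Delta$ repeatedly, we find by induction that $|\nabla^jh|^2$ equals a polynomial in $h,\dots,\nabla^jh$ of degree at most one in $\nabla^jh$. Therefore each $|\nabla^jh|$, and so each $|\nabla^jS|$, is bounded in terms of $j$ and $\lambda_1,\dots,\lambda_m$.

Each eigenprojection $\Pi$ of $S$ is a fixed polynomial in $S$, and $\Pi(\nabla_XS)\Pi=0$. Differentiating this identity expresses $\Pi(\nabla^mS)\Pi$ as a polynomial in $S,\dots,\nabla^{m-1}S$. By the Gau\ss\ and Codazzi equations, the $(m+2)$-tensor $\nabla^mS$ is symmetric up to a polynomial in $\phi,U,S,\dots,\nabla^{m-1}S$. In an eigenbasis each of its components has a repeated index. So $\nabla^mS$ is itself such a polynomial.

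It follows that, along a geodesic of $M$, a parallel frame and the components of $S,\dots,\nabla^{m-1}S$ satisfy a fixed analytic system of ordinary differential equations, with initial values in a fixed compact set. Thus the exponential map of $M$ at any point, regarded as a map into $\C P^n$, is analytic. It extends to a ball of uniform radius as an immersion with uniform bounds, and by analyticity the extension has the same principal curvatures. The maximal analytic continuation of $M$ is therefore complete, and the last assertion follows from the uniform bounds.
\end{proof}

From now on our hypersurfaces are complete. Suppose that $\lambda_1=\cot t$ is simple. On the universal cover of $\tM$ we choose a horizontal unit vector field $e$ with $Se=\lambda_1e$, and we put
\[
\beta=\langle e,U\rangle,\qquad y=\Phi_t,\qquad \zeta=\Phi_{t+\pi/2},\qquad W=e+\beta\sin t\cos t\,V.
\]

\begin{lemma}\label{lines}
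Along the integral curves of $W$ we have
\begin{align*}
y'&=\beta\sin^2t\;i\zeta,\\
\zeta'&=-e/\sin t-\beta\cos^2t\;iy+\beta\sin 2t\;i\zeta,\\
e'&=\zeta/\sin t+\kappa+\beta\sin t\cos t\;ie,
\end{align*}
where $\kappa=\nabla_ee$. Moreover $|\beta'|\leq|\kappa|\leq 3|\beta|/(\lambda_1-\lambda_2)$.
\end{lemma}

\begin{proof}
On $M$ we have $\langle(\nabla_XS)e,e\rangle=0$ for all $X$. So \eqref{codazzi} gives $(\lambda_1-S)\kappa=(\nabla_eS)e=-3\beta\phi e$. Also $e(\beta)=\langle\kappa,U\rangle$ and $V(\beta)=0$. The derivatives of $z,\xi,e$ in the direction $e$ are $e$, $-\lambda_1e-\beta\,iz$ and $-z+\lambda_1\xi+\kappa$. Differentiation in the direction $V$ multiplies each of $z,\xi,e$ by $i$. The formulae follow.
\end{proof}

\section{The Extreme Principal Curvatures}

Replacing $\xi$ by $-\xi$ interchanges the roles of $\lambda_1$ and $\lambda_m$, so we state our results only for $\lambda_1$. We begin with the case in which it is multiple.

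\begin{proposition}\label{multiple}
If $\lambda_1=\lambda_2$, then $M$ is an open part of a homogeneous hypersurface.
\end{proposition}

\begin{proof}
By \eqref{interlace}, $t=t_1$ is a focal value at every point. We restrict to an open set on which its multiplicity $k\geq1$ is constant. There $y=\Phi_t$ has constant rank and maps locally onto a submanifold $Y$ of the sphere. With $\zeta=\Phi_{t+\pi/2}$, the map $(y,\zeta)$ is a local diffeomorphism into the unit normal bundle of $Y$.

Fix $y\in Y$, and let $\zeta$ be any unit normal vector at $y$, with shape operator $A_\zeta$. Choose an orthonormal basis $(e_j)$ of $\{y,\zeta\}^\perp$ consisting of $k$ normal vectors and of eigenvectors of $A_\zeta$. Define $\theta_j$ modulo $\pi$ by $\theta_j=t$ for the former and by $A_\zeta e_j=\cot(\theta_j-t)e_j$ for the latter. If $\zeta$ comes from a point of $\tM$, these are the principal directions and the focal values at that point. We put $w_j=\langle iy,e_j\rangle^2+\langle i\zeta,e_j\rangle^2$ and
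\[
p_\zeta(s)=\sin^k(t-s)\det\bigl(\cos(t-s)+\sin(t-s)A_\zeta\bigr),\qquad
\alpha_\zeta(s)=\sum_jw_j\cot(\theta_j-s).
\]
The zeros of $p_\zeta$ are the focal values. Both $p_\zeta$ and $p_\zeta\alpha_\zeta$ are polynomial in $\zeta$, and
\begin{equation}\label{parity}
p_{-\zeta}(2t-s)=(-1)^kp_\zeta(s),\qquad \alpha_{-\zeta}(2t-s)=-\alpha_\zeta(s).
\end{equation}

At a point of $\tM$ we have $i\Phi_s=d\Phi_s(V)$. This gives $\langle V,e_j\rangle^2=w_j\sin^2\theta_j$ and $\sum w_j\sin^2(\theta_j-s)=1$ for all $s$. Hence $\sum w_j\cos^2(\theta_j-s)=1$ and $\sum w_j\sin 2(\theta_j-s)=0$. Expanding $\sin^3\theta_j=\sin^3((\theta_j-s)+s)$ and using these three identities, we get
\[
\langle(h-\cot s)^{-1}V,V\rangle=-\sin s\sum_j\frac{w_j\sin^3\theta_j}{\sin(\theta_j-s)}
=-\sin^4s\,\bigl(\alpha_\zeta(s)+\omega(s)\bigr),
\]
where $\omega(s)=\cot^3s+3\cot s$. By Cramer's rule the left-hand side is equal to $\prod(\lambda_j-\cot s)/\det(h-\cot s)$. Therefore
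\[
p_\zeta(s)\bigl(\alpha_\zeta(s)+\omega(s)\bigr)=C_\zeta\,q(s),\qquad q(s)=\frac{1}{\sin^3s}\prod_{j=1}^m\sin(t_j-s),
\]
with a number $C_\zeta\neq0$. The left-hand side is polynomial in $\zeta$. It is a multiple of $q$ on an open subset of the unit normal sphere at $y$, and hence on the whole sphere. Combining the equations for $\zeta$ and $-\zeta$ by means of \eqref{parity}, we obtain a number $C'$ with
\begin{equation}\label{pencil}
p_\zeta(s)\bigl(\omega(s)+\omega(2t-s)\bigr)=C_\zeta\,q(s)+C'q(2t-s).
\end{equation}

If $t=\pi/2$, the left-hand side vanishes, so the principal curvatures are symmetric about $0$. As $\lambda_1=0$, this gives $S=0$, which is impossible. For $t\neq\pi/2$ we have
\[
\omega(s)+\omega(2t-s)=v^2(v-3\cot 2t),\qquad v=\frac{2\sin 2t}{\cos(2s-2t)-\cos 2t}.
\]
If $\cos 2t\neq0$, this function vanishes when $\cos(2s-2t)=(2+\cos^22t)/(3\cos 2t)$. Such an $s$ is not real, so $q(s)$ and $q(2t-s)$ are nonzero, and \eqref{pencil} determines $C'/C_\zeta$. If $\cos 2t=0$, we let $\operatorname{Im}s\to\infty$. Then $|q(s)|$ and $|q(2t-s)|$ grow like $e^{(m-3)\operatorname{Im}s}$, whereas the left-hand side of \eqref{pencil} is $O(e^{(m-5)\operatorname{Im}s})$. Again $C'/C_\zeta$ is determined.

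Thus $p_\zeta$ is determined by $\lambda_1,\dots,\lambda_m$ up to a factor. So $\tM$ has constant principal curvatures on an open set, and everywhere by analyticity. Hence $\tM$ and $M$ are isoparametric. Finally, an isoparametric hypersurface with constant principal curvatures in $\C P^n$ is an open part of a homogeneous one; see \cite{Wa82,Ki86} and the list of equivalences in \cite[Section~1]{GTY15}.
\end{proof}

We now consider all hypersurfaces in $\C P^n$ with the given principal curvatures. Let $\theta_+$ and $\theta_-$ be the minima of $\theta_1$ and of $\pi-\theta_{m+1}$ over all points of their preimages. These minima are attained by Proposition~\ref{complete}. No focal value lies in the interval $(-\theta_-,\theta_+)$, whose length we denote by
\[
G=\theta_++\theta_-<\pi.
\]
The following lemma says that principal curvatures cannot accumulate behind a simple extreme one.

\begin{lemma}\label{nocluster}
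If $\lambda_1>\lambda_2$ and $n\geq3$, then $t_5\geq\theta_++G/10$.
\end{lemma}

\begin{proof}
We write $t=t_1$ and assume that $t_5<\theta_++G/10$.

Suppose first that $\beta$ vanishes at a point $x$ of one of our hypersurfaces. Let $\sigma$ be the flow of $W$ at time $\pi\sin t$. By Lemma~\ref{lines} we have $|\beta'|\leq C|\beta|$, and the equations for $y,\zeta,e$ differ by $O(\beta)$ from those of a uniform rotation. Hence $y\circ\sigma=y+O(\beta)$ and $\zeta\circ\sigma=-\zeta+O(\beta)$, that is, $\Phi_s\circ\sigma=\Phi_{2t-s}+O(\beta)$. It follows that
\[
d\Phi_s\circ d\sigma=d\Phi_{2t-s}\quad\text{on }\ker d\beta_x.
\]
By \eqref{interlace} the interval $(t,\theta_++G/10)$ contains the focal values $\theta_3,\theta_4,\theta_5$ at $x$. As $\ker d\beta_x$ has codimension at most one, Lemma~\ref{index} shows that the reflected interval $(2t-\theta_+-G/10,t)$ contains at least two focal values at $\sigma(x)$. But this interval lies in $(-\theta_-,t)$, where $\theta_1$ is the only possible focal value. This is a contradiction.

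Now suppose that $\beta$ never vanishes. Since $\det(h-\lambda_1)=-\beta^2\prod_{j>1}(\lambda_j-\lambda_1)$, we then have $\theta_1<t<\theta_2$ everywhere. Put $b=\theta_+-G/10$. The maps $\Phi_b$ and $\Phi_t$ are immersions, and $b<t<t_2<b+0.2G$. We fix $x_0\in\tM$ and define
\[
p=\Phi_{b-0.3G}(x_0),\qquad f_0=d(p,\Phi_b(\cdot)),\qquad f_1=d(p,\Phi_t(\cdot)).
\]
Then $|f_0-f_1|<0.2G$. Let $I=[0.25G,0.8G]$. At a critical point of $f_0$ or $f_1$ with $f_0\in I$ we have $p=\Phi_{b\mp f_0}$. Note that $b-f_0>-\theta_-$ and $b+f_0>t_2\geq\theta_2$. By Lemma~\ref{index}, such a critical point of $f_0$ is a nondegenerate minimum or has index at least two. Such a critical point of $f_1$ has positive index, due to $\theta_1$ in the first case and to $\theta_2$ in the second. By the compactness in Proposition~\ref{complete}, there is $\eta>0$ such that the following holds on $\{f_0\in I\}$:
\begin{itemize}
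\item[(a)] if $|\nabla f_0|<\eta$, then $\nabla^2f_0\geq\eta$, or $\nabla^2f_0\leq-\eta$ on some plane;
\item[(b)] if $|\nabla f_1|<\eta$, then $\nabla^2f_1$ has an eigenvalue $\leq-\eta$.
\end{itemize}
All derivatives of $f_0$ and $f_1$ are bounded on this set.

As $\tM$ has bounded geometry, it carries a proper function $\psi\geq0$ with bounded gradient and Hessian. For small $\varepsilon>0$ let $f=f_0+\varepsilon\psi$. After perturbing $\psi$ we may assume that $f$ is a Morse function on $\{f_0\in I\}$. By (a) it has no critical point of index one there. It has a local minimum $x_\varepsilon$ close to $x_0$. Let $K_\ell$ be the component of $x_\varepsilon$ in the compact set $\{f\leq\ell\}$.

We claim that $f_0>0.27G$ on $K_\ell$ for $\ell\leq0.8G$. Otherwise consider the first level $\ell$ at which this fails. Up to this level $K_\ell$ does not merge with another component, as that would require a critical point of index one. So $x_\varepsilon$ is the only local minimum of $f$ in $K_\ell$, and the minimum of $f_0$ on $K_\ell$ equals $0.27G$. Let it be attained at $x$. Then $|\nabla f_0(x)|=O(\varepsilon)$, since otherwise both $f_0$ and $f$ would decrease in the direction $-\nabla f_0$. We now apply (a). If $\nabla^2f_0(x)\geq\eta$, then $f$ has a second local minimum in $K_\ell$, at distance $O(\varepsilon)$ from $x$. In the other case, choose a unit vector $X$ with $\nabla^2f_0(X,X)\leq-\eta$ and $df(X)\leq0$. A geodesic of small length, independent of $\varepsilon$, in the direction $X$ stays in $K_\ell$ and ends at a point with $f_0<0.27G$. Both cases are impossible, which proves the claim.

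The function $f_1+\varepsilon\psi$ is less than $0.55G$ at $x_\varepsilon$ and at least $0.6G$ on the boundary of $K_{0.8G}$. So it has an interior minimum, and there $f_0\in I$. For small $\varepsilon$ this contradicts (b).
\end{proof}

The next lemma replaces Cartan's identity. What matters is that the constant in it does not depend on $n$.

\begin{lemma}\label{cartan}
Let $\mu=\cot\theta_+$ and $\chi(\lambda)=(\mu-\lambda)(1+\mu\lambda)$. Then, for every $\tau>\mu$,
\[
\sum_{j=1}^m\chi(\lambda_j)\leq\mu\qquad\text{and}\qquad\sum_{j=1}^m\frac{\chi(\lambda_j)}{(\tau-\lambda_j)^2}\leq C,
\]
where $C$ depends only on upper bounds for $\tau$ and $1/(\tau-\mu)$.
\end{lemma}

\begin{proof}
Choose $\tM$, a point $x$ and a unit vector $e\in T_x\tM$ with $he=\mu e$. Dots denote covariant derivatives at $x$ along the geodesic in the direction $e$. For any extension $E$ of $e$, the function $\langle(\mu-h)E,E\rangle$ is nonnegative and vanishes at $x$. Its first derivative and the Codazzi equation of $\tM$ give $\dot he=0$. Its second derivative in a direction $X$, with $Y=\nabla_XE$, gives
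\[
(\nabla^2_{X,X}h)(e,e)\leq-4\langle\dot hX,Y\rangle+2\langle(\mu-h)Y,Y\rangle.
\]
By the Ricci identity the left-hand side is $\langle(\ddot h+\chi(h))X,X\rangle$. We take $Y=Q\dot hX$, where $Q=(\tau'-h)^{-1}$ and $\tau'=(\tau+\mu)/2$, and obtain
\begin{equation}\label{maxineq}
\ddot h+\chi(h)\leq-2\,\dot hQ\dot h.
\end{equation}
Since $\tr\ddot h=0$ and $\tr\chi(h)=\sum\chi(\lambda_j)-\mu$, the first inequality follows.

For the second one, $C$ denotes various constants as in the statement. Since $\dot he=0$, the first two derivatives of $z$ and $\xi$ along the geodesic are bounded by $C$ at $x$. Thus $B$, $\dot B$ and $\ddot B$ have rank at most six and norm at most $C$. Let $R=(\tau-S)^{-1}$. The operator norms of $R$ and $RS$ are at most $C$. As $\tr R$ is constant,
\[
\tr(R^2\ddot S)+2\tr(R\dot SR\dot SR)=0.
\]
Let $R_0=R-\tau^{-1}V\otimes V$. This is the inverse of the compression of $\tau-h$ to $V^\perp$, so $R_0\leq(\tau-h)^{-1}$. Also $(\tau-h)R_0=1-V\otimes V-BR_0$ is bounded by $C$, and so is $R\dot SV=-RS\dot V$. We put $Z=\dot hR$ and let $\nu$ be the Hilbert--Schmidt norm of $(\tau-h)^{-1}Z$. Inserting $S=h-B$, we get
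\[
-\tr(R^2\ddot h)\leq2\tr(R\dot SR_0\dot SR)+C\leq2\tr(Z^TR_0Z)+C\nu+C.
\]
On the other hand, $Q-R_0\geq(\tau-\tau')(\tau-h)^{-2}$. Hence \eqref{maxineq} yields
\[
\tr(R^2\chi(h))\leq-2(\tau-\tau')\nu^2+C\nu+C\leq C.
\]
Finally, $\tr(R^2\chi(h))$ and $\tr(R^2\chi(S))$ differ by at most $C$, and $\chi(0)>0$.
\end{proof}

Together the two lemmas force the focal points to approach the hypersurface.

\begin{proposition}\label{smallgap}
Consider a sequence of hypersurfaces with constant principal curvatures in $\C P^n$, $n\to\infty$, for which $\lambda_1$ and $\lambda_m$ are simple. Then $G\to0$.
\end{proposition}

\begin{proof}
Otherwise we may assume that $\theta_\pm\to\bar\theta_\pm$ with $\bar G=\bar\theta_++\bar\theta_->0$, and that the measures $\frac1m\sum\delta_{t_j}$ converge weakly to a probability measure $\nu$ on $[0,\pi]$. By Lemma~\ref{nocluster}, $\nu$ is supported in $[\bar\theta_++\bar G/10,\,\pi-\bar\theta_--\bar G/10]$. We claim that
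\begin{equation}\label{balance}
\int\cot(t-\bar\theta_+)\,d\nu(t)\leq0.
\end{equation}
If $\bar\theta_+>0$, we fix $\tau>\cot\bar\theta_+$ and divide the second inequality of Lemma~\ref{cartan} by $m$. Its terms are uniformly bounded. Letting first $n\to\infty$ and then $\tau\to\cot\bar\theta_+$ gives \eqref{balance}, because $\chi(\cot t)/(\mu-\cot t)^2=\cot(t-\theta_+)$. If $\bar\theta_+=0$, we divide the first inequality by $m\mu^2$. Now $\bar\theta_->0$, so the $\lambda_j$ with $j\geq5$ are uniformly bounded and satisfy $\chi(\lambda_j)/\mu^2=\lambda_j+o(1)$. The four remaining terms $\chi(\lambda_j)/\mu^2$ are bounded from below. Again \eqref{balance} follows.

Reversing $\xi$ gives $\int\cot(t+\bar\theta_-)\,d\nu(t)\geq0$. This contradicts \eqref{balance}, since $\cot(t-\bar\theta_+)>\cot(t+\bar\theta_-)$ on the support of $\nu$.
\end{proof}

\section{The Classification}

In view of Proposition~\ref{multiple} it remains to show that $\lambda_1$ and $\lambda_m$ cannot both be simple when $n$ is large. We assume that there is a sequence as in Proposition~\ref{smallgap} and derive a contradiction. We omit the index of the sequence. The symbols $O$ and $o$ refer to $n\to\infty$ and are uniform in all points involved, and matrices are measured in the operator norm.

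We know that $G\to0$. From \eqref{interlace} we get $t_1-\theta_+=O(G^2)$. By Lemma~\ref{nocluster} we can pass to a subsequence for which there are $k_+\in\{1,2,3,4\}$ and $\gamma>0$ with
\[
t_{k_+}-\theta_+=o(G),\qquad t_{k_++1}-\theta_+\geq2\gamma G.
\]
We define $k_-$ in the same way for $-\xi$. Next we choose a scale $r$ with
\[
r=o(G),\qquad G^{3/2}=o(r),\qquad t_{k_+}-\theta_+=o(r),
\]
and such that the last condition also holds for $-\xi$. By \eqref{interlace},
\begin{equation}\label{pinching}
\theta_j=\theta_++o(r)\ \text{ for } j\leq k_+,\qquad
\theta_++\gamma G\leq\theta_j\leq\pi-\theta_-\ \text{ for } j>k_+.
\end{equation}

Let $\widehat M$ be the universal cover of $\tM$ and $\Omega=\widehat M\times(-\theta_-,\theta_+)$. We equip $\Omega$ with the metric for which $\Phi(x,s)=\Phi_s(x)$ is a local isometry into the sphere. The function $s$ has unit gradient, which we regard as a vector in $\R^{2n+2}$. For fixed $\delta>0$ the set
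\[
\Omega_\delta=\{-\theta_-+\delta r\leq s\leq\theta_+-\delta r\}
\]
is complete, and $\nabla^2s=O(1/r)$ on it. The map $\Phi$ sends the ball of radius $\delta r$ about any point of $\Omega_\delta$ isometrically onto a ball in the sphere. We denote by $d_\Omega$ the length metric of $\Omega_{1/2}$. We call $\theta_+$ and $-\theta_-$ the upper and the lower \emph{end} of $\Omega$. Everything we say about the upper end has a counterpart for the lower end.

Our first aim is to show that, near the ends, the level sets of $s$ are close to round cylinders. The estimate has to be independent of the dimension. The first step of the following proof is taken from John \cite{Jo68}.

\begin{lemma}\label{flat}
Consider a sequence of smooth functions $\Psi$ on the unit balls of Euclidean spaces. Assume that at each point $\nabla^2\Psi$ is within $o(1)$ of an orthogonal projection of fixed rank $l$. Then there are orthogonal projections $P$ of rank $l$ such that $\nabla\Psi(a)=\nabla\Psi(0)+Pa+o(1)$ for $|a|\leq1/2$.
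\end{lemma}

\begin{proof}
We may assume that $\Psi$ and $\nabla\Psi$ vanish at $0$. The differential of $T(a)=a-2\nabla\Psi(a)$ is within $o(1)$ of an orthogonal map. So $T$ is $(1+o(1))$-Lipschitz. Its local inverse at $0$ continues along rays to a ball of radius $1-o(1)$, where it is also $(1+o(1))$-Lipschitz. Thus $T$ preserves distances on $\{|a|\leq1/2\}$ up to $o(1)$.

It suffices to prove the assertion along an arbitrary nonprincipal ultrafilter. In the ultraproduct, which is a Hilbert space, the limit of $T$ fixes $0$ and preserves distances. Hence it is the restriction of a linear isometry $1-2P$. The map $P$ is the gradient of the limit of $\Psi$, so it is symmetric. Therefore $P$ is an orthogonal projection, and the limit of $\Psi$ is $\frac12|Pa|^2$.

If $P$ had rank greater than $l$, then $\Psi-\frac14|a|^2$ would have a local minimum on some $(l+1)$-dimensional subspace. At that point $\nabla^2\Psi\geq\frac12$ on this subspace, contrary to the assumption. So $P$ has finite rank and is the limit of projections of the same rank, which we also call $P$. Then $\Psi-\frac12|Pa|^2-\frac14|a|^2$ has a local maximum, at which $\nabla^2\Psi\leq P+\frac12$. This shows that the rank is at least $l$.
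\end{proof}

\begin{lemma}\label{cylinder}
Fix $L>0$, and let $a\in\Omega_{1/2}$ with $\theta_+-s(a)\leq Lr$. There are a point $c\in\R^{2n+2}$ and an orthogonal projection $P$ of rank $k_++1$, with $P\Phi(a)=o(1)$, such that
\[
(\theta_+-s)\nabla s=P(c-\Phi)+o(r)
\]
at all points that can be joined to $a$ by a path of length at most $Lr$ in $\Omega_{1/4}$.
\end{lemma}

\begin{proof}
Dilate the parallel hypersurface $\Phi_{\theta_+-r}$ by the factor $1/r$ and form the Euclidean cone over it. By \eqref{pinching}, at bounded distance from the dilated sphere this cone has $k_+$ principal curvatures equal to $1+o(1)$, and the others are $o(1)$. On the ball of radius $1/2$ about a point $z_0$ of the dilated hypersurface, let $\varrho$ be the signed distance to the sheet of the cone through $z_0$. The Hessian of $\Psi=\frac12(1-\varrho)^2$ has the eigenvalue $1$ in the normal direction. It has the eigenvalue $(1-\varrho)\lambda/(1-\varrho\lambda)$ for each principal curvature $\lambda$. So Lemma~\ref{flat} applies with $l=k_++1$, and
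\[
(1-\varrho)\nabla\varrho=\nabla\varrho(z_0)-P(\,\cdot-z_0)+o(1)
\]
on the ball of radius $1/4$. Restricting this to the normal line and to the generator of the cone through $z_0$, we see that $P$ fixes the first direction and annihilates the second, up to $o(1)$. Undoing the dilation, we obtain the asserted formula near a point of the level $s=\theta_+-r$.

The affine maps obtained at nearby points agree up to $o(r)$ on a ball of radius comparable to $r$. Hence the formula persists along paths of length $O(r)$ in this level. It extends to the other levels by moving along the normal geodesics, because by \eqref{pinching} this changes the lengths of the paths in question by a bounded factor.
\end{proof}

We call the affine subspace $\{P(\,\cdot-c)=0\}$ the \emph{axis} at $a$. On the region in Lemma~\ref{cylinder}, $\theta_+-s$ is the distance from $\Phi$ to the axis up to $o(r)$. Consequently, if $\delta'>\delta\geq1/4$, a path of length $O(r)$ in the sphere that starts at $\Phi(a)$ and keeps a distance $\delta'r$ from the axis lifts to $\Omega_\delta$. The same holds for homotopies through such paths.

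If $k_+=1$, a loop around the axis need not lift to a closed loop. The next lemma shows that the resulting change of $s$ is extremely small.

\begin{lemma}\label{turn}
If $k_+=1$, there are local isometries $\rho^\pm:\Omega_{1/4}\to\Omega$ with
\[
\Phi\circ\rho^\pm=\Phi,\qquad s\circ\rho^\pm=s+O(G^6/r).
\]
If $a\in\Omega_{1/2}$ and $\theta_+-s(a)=O(r)$, then $\rho^+(a)$ and $\rho^-(a)$ are the endpoints of the lifts from $a$ of two loops of length $O(r)$ that wind once around the axis, in opposite directions.
\end{lemma}

\begin{proof}
We have $t=t_1\leq2G$ and $t_2\geq t+\gamma G$, so $1/(\lambda_1-\lambda_2)=O(t)$. By Lemma~\ref{lines}, $\kappa$ and $\beta'$ are $O(t)$ along an integral curve $x(\tau)$ of $W$. With $\hat e=e+\beta\sin t\cos^2t\;iy$ we get
\[
\zeta'=-\hat e/\sin t+O(t),\qquad \hat e'=\zeta/\sin t+O(t).
\]
Therefore, for $|\tau|\leq T=2\pi\sin t$,
\[
\zeta(\tau)=\cos\Bigl(\frac{\tau}{\sin t}\Bigr)\zeta(0)-\sin\Bigl(\frac{\tau}{\sin t}\Bigr)\hat e(0)+O(t^2),\qquad
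\beta(\tau)=\beta(0)+O(t^2).
\]
We integrate $y'=\beta\sin^2t\;i\zeta$ over a full period. The leading term cancels, and we obtain
\[
y(\pm T)-y(0)=O(t^5),\qquad \zeta(\pm T)-\zeta(0)=O(t^2).
\]
Let $a=(x(0),s)\in\Omega_{1/4}$ and $a^\pm=(x(\pm T),s)$. Recall that $\Phi_s=\cos(s-t)y+\sin(s-t)\zeta$, where $s-t=O(G)$ and $y,\zeta$ are orthonormal. It follows that
\[
\Phi(a)-\Phi(a^\pm)=O(G^3),\qquad \langle\Phi(a),\nabla s(a^\pm)\rangle=O(G^5).
\]
As $G^3=o(r)$, there is a unique point $\rho^\pm(a)$ near $a^\pm$ with the same image as $a$. It depends continuously on $a$, so $\rho^\pm$ is a local isometry. Taylor's formula gives $s(\rho^\pm(a))-s(a)=O(G^5+G^6/r)=O(G^6/r)$.

If $\theta_+-s=O(r)$, the path $(x(\tau),s)$ from $a$ to $a^\pm$ has length $O(r)$. Along it $\nabla s=\zeta+o(1)$ runs once around a great circle, up to $o(1)$. By Lemma~\ref{cylinder} its image winds once around the axis.
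\end{proof}

By a \emph{word} we mean a composition of the maps $\rho^\pm$ (if $k_+=1$) and of their counterparts for the lower end (if $k_-=1$). The identity is the empty word. A word $w$ of length $O(r^{-2})$ changes $s$ by
\begin{equation}\label{drift}
O(G^6/r^3)=o(r).
\end{equation}
So $w$ is defined on $\Omega_{1/2}$ and maps $\Omega_1$ into $\Omega_{3/4}$. Projecting paths back into $\Omega_{1/2}$ along normal geodesics, we also see that $d_\Omega(wa,wb)\leq2d_\Omega(a,b)$ for $a,b\in\Omega_{3/4}$.

\begin{lemma}\label{local}
There is an absolute constant $C_0\geq20$ such that the following holds for each fixed $L$ and all large $n$.
\begin{itemize}
\item[(a)] If $a\in\Omega_1$ and $d(p,\Phi(a))\leq3r$, there is $b\in\Omega_1$ with $d(p,\Phi(b))\leq2r$ and $d_\Omega(a,b)\leq C_0r$.
\item[(b)] If $a,b\in\Omega_{3/4}$, $d_\Omega(a,b)\leq Lr$ and $d(\Phi(a),\Phi(b))\leq20r$, then $d_\Omega(wa,b)\leq C_0r$ for a word $w$ whose length is bounded in terms of $L$.
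\end{itemize}
\end{lemma}

\begin{proof}
If $s(a)$ is at distance more than $(L+4)r$ from both ends, then $\Phi$ is an isometry on the ball of radius $(L+3)r$ about $a$, and both assertions are clear. So we assume that $a$ is near the upper end and use Lemma~\ref{cylinder}. Two points at distance at most $20r$ from each other, and at least $0.7r$ from the axis, can be joined by a path of length at most $C_0r$ that keeps a distance $2r/3$ from the axis. Such paths lift to $\Omega_{1/2}$.

For (a) we join $\Phi(a)$ in this way to a point within $2r$ of $p$ whose distance from the axis is at least $3r/2$, and lift the path.

For (b) we join $\Phi(b)$ to $\Phi(a)$ and lift the path starting at $b$. Its endpoint $a'$ satisfies $\Phi(a')=\Phi(a)$ and $d_\Omega(a',b)\leq C_0r$. The path from $a$ via $b$ to $a'$ projects to a loop of length $O(r)$ that keeps a distance $0.4r$ from the axis. If $k_+\geq2$, this loop can be contracted through loops of the same kind, and so $a'=a$. If $k_+=1$, its homotopy class is given by its winding number, which is bounded in terms of $L$. Then Lemma~\ref{turn} shows that $a'=wa$ for a word of that length.
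\end{proof}

We now pass from the scale $r$ to the scale of the whole sphere. This is where \eqref{drift} is needed in full strength.

\begin{proposition}\label{monodromy}
Fix $A>0$. If $a,b\in\Omega_1$, $d_\Omega(a,b)\leq A$ and $d(\Phi(a),\Phi(b))\leq10r$, then $d_\Omega(wa,b)\leq C_0r$ for a word $w$ of length $O(r^{-2})$.
\end{proposition}

\begin{proof}
Join $a$ to $b$ by a path of length $O(1)$ in $\Omega_1$. Its image and the short geodesic from $\Phi(a)$ to $\Phi(b)$ form a loop of length $O(1)$. For large $n$ such a loop misses a ball of radius $1$. So the two curves are homotopic with fixed endpoints by an $O(1)$-Lipschitz homotopy. We thus find points $p_{ij}$, $0\leq i,j\leq q=O(1/r)$, such that neighbouring points have distance at most $r$, $p_{i0}=\Phi(a)$ and $p_{iq}=\Phi(b)$. The row $i=0$ lies on the image of the path, and the row $i=q$ lies on the geodesic.

We choose points $a_{ij}\in\Omega_1$ with $a_{i0}=a$ as follows. For $i=0$ we take the corresponding points of the path, so that $a_{0q}=b$. For $0<i<q$ we apply Lemma~\ref{local}(a) successively to get $d(p_{ij},\Phi(a_{ij}))\leq2r$. For $i=q$ we put $a_{qj}=a$. Then
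\[
d_\Omega(a_{ij},a_{i,j+1})\leq C_0r,\qquad d(\Phi(a_{ij}),\Phi(a_{i+1,j}))\leq20r.
\]
If $d_\Omega(wa_{i+1,j},a_{ij})\leq C_0r$, then $d_\Omega(wa_{i+1,j+1},a_{i,j+1})\leq4C_0r$. By Lemma~\ref{local}(b) we can reduce this bound to $C_0r$ by adding a bounded number of letters to $w$. By induction on $j$ there are words $w_i$ of length $O(q)$ with $d_\Omega(w_ia_{i+1,q},a_{iq})\leq C_0r$.

We compose these $q$ words, passing from $a_{qq}=a$ to $a_{0q}=b$. After each composition the distance is at most $3C_0r$, and we again reduce it to $C_0r$ by Lemma~\ref{local}(b). The resulting word has length $O(q^2)$.
\end{proof}

This enables us to replace $\tM$ by a closed embedded hypersurface with the topological properties of an isoparametric one.

\begin{proposition}\label{decomposition}
For large $n$ there is a closed connected embedded hypersurface $\Sigma$ that divides $S^{2n+1}$ into two compact domains $D_\pm$ such that the homotopy fibres of the inclusions $\Sigma\to D_\pm$ are homotopy equivalent to $S^{k_\pm}$.
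\end{proposition}

\begin{proof}
Fix $a_0\in\Omega_1$, and let $\mathcal A$ be the set of all $a\in\Omega_1$ with $d_\Omega(a_0,a)\leq4C_0$. Applying Lemma~\ref{local}(a) along geodesics from $\Phi(a_0)$, we see that every point of the sphere is within $2r$ of $\Phi(\mathcal A)$.

For $a\in\mathcal A$ we define a function $u_a$ on the ball $B_a$ of radius $5r$ about $\Phi(a)$. If $s(a)$ is at distance more than $10r$ from both ends, then $u_a=s\circ\Phi^{-1}$, where $\Phi^{-1}$ is the local inverse at $a$. Otherwise $u_a=\theta_+-|P(\,\cdot-c)|$ or $u_a=-\theta_-+|P(\,\cdot-c)|$, with the data of Lemma~\ref{cylinder} for the nearer end.

We claim that $u_a=u_b+o(r)$ on $B_a\cap B_b$. Indeed, Proposition~\ref{monodromy} provides a local isometry $w$ with $d_\Omega(wa,b)\leq C_0r$, $\Phi\circ w=\Phi$ and $s\circ w=s+o(r)$. This proves the claim if $s(a)$ is at distance more than $3C_0r$ from the ends. Otherwise it shows that the distance functions from the axes at $a$ and at $b$ agree up to $o(r)$ on a ball of radius $r/4$. Their squares are quadratic polynomials. So the two projections $P$ agree up to $o(1)$, and the two axes agree up to $o(r)$ near $\Phi(a)$. The claim follows.

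A partition of unity now gives a smooth function $u$ on the sphere with $u=u_a+o(r)$ on each $B_a$. On the region $\{-\theta_-+r\leq u\leq\theta_+-r\}$ the functions $u_a$ have Hessians $O(1/r)$. Hence their gradients agree up to $o(1)$ on the concentric balls of radius $4r$. We choose a smooth vector field $N$ with $|N|\leq2$ that equals $\nabla u_a+o(1)$ there. We replace $u$ by its average along the flow of $N$ over a time interval whose length is $o(r)$, but large compared with $\sup|u-u_a|$. Then we still have $u=u_a+o(r)$, and in addition
\[
du(N)=1+o(1)\qquad\text{on }\{-\theta_-+2r\leq u\leq\theta_+-2r\}.
\]
All levels of $u$ in this range are therefore isotopic closed embedded hypersurfaces. We put
\[
\Sigma=\{u=\theta_+-3r\},\qquad D_+=\{u\geq\theta_+-3r\},\qquad D_-=\{u\leq\theta_+-3r\}.
\]
As $D_-$ is diffeomorphic to $\{u\leq-\theta_-+3r\}$, it suffices by symmetry to consider $D_+$.

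Near any of its points, $D_+$ is the solid cylinder of radius $3r$ about the local axis, up to an error $o(r)$. By a partition of unity we find continuous maps $p\mapsto P(p)$ and $p\mapsto c(p)$ on $D_+$ with the following properties. $P(p)$ is an orthogonal projection of rank $k_++1$ within $o(1)$ of the local one, and $c(p)$ is within $o(r)$ of the foot of $p$ on the local axis. Let $E\to D_+$ be the unit sphere bundle of the vector bundle with fibres $\operatorname{im}P(p)$. The inclusion $\Sigma\to D_+$ lifts to the map
\[
\iota:\Sigma\to E,\qquad \iota(p)=\Bigl(p,\frac{P(p)(p-c(p))}{|P(p)(p-c(p))|}\Bigr).
\]
Conversely, for $(p,v)\in E$ we project $c(p)+3rv$ radially to the sphere and then along the flow of $N$ to $\Sigma$. This moves the point by $o(r)$ and defines a map $\jmath:E\to\Sigma$.

The map $\jmath\circ\iota$ moves points by $o(r)$. It is homotopic to the identity by short geodesics, projected to $\Sigma$ along the flow. Next, $\iota(\jmath(p,v))=(p',v+o(1))$ with $d(p,p')\leq7r$. Since the solid cylinder is convex, the geodesic from $p$ to $p'$ leaves $D_+$ by at most $o(r)$, and we push it back along the flow. The projection $P$ varies by $o(1)$ along the resulting path, so we can carry $v$ along by orthogonal projection. Thus $\iota\circ\jmath$ is homotopic to the identity as well.

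Hence $\iota$ is a homotopy equivalence, and the homotopy fibre of $\Sigma\to D_+$ is $S^{k_+}$. In particular both inclusions induce bijections between components. As the sphere is connected, so are $\Sigma$ and $D_\pm$.
\end{proof}

We conclude with the following part of a theorem of Grove and Halperin \cite[Theorem~1.3]{GH87}; their table is also reproduced in \cite[Theorem~4.4]{DGK23}.

\begin{theorem}[Grove, Halperin]\label{GH}
Let $\Sigma\to D_\pm$ be maps of connected CW complexes whose homotopy fibres are spheres of dimensions $k_\pm\geq1$. Let $F$ be a component of the homotopy fibre of the inclusion of $\Sigma$ into the double mapping cylinder. Then $F$ is nilpotent and is rationally equivalent to a product one of whose factors is a loop space $\Omega S^j$, where $j\geq2$ is bounded in terms of $k_+$ and $k_-$.
\end{theorem}

We apply this to the decomposition in Proposition~\ref{decomposition}, whose double mapping cylinder is $S^{2n+1}$. The rational cohomology of $\Omega S^j$ contains a class of degree $j-1$ or $2j-2$ all of whose powers are nonzero. So $H^*(F;\mathbb{Q})$ contains such a class in a positive degree $d$, and $d$ is bounded independently of $n$ because $k_\pm\leq4$. The sphere is $2n$-connected, so for $2n>d$ this class is the pullback of a class on $\Sigma$. But a class of positive degree on a compact manifold is nilpotent. This is the desired contradiction.

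Thus there is an integer $n_0$, which we take greater than $15$, such that for $n\geq n_0$ the largest or the smallest principal curvature of $M$ is multiple. By Proposition~\ref{multiple}, $M$ is an open part of a homogeneous hypersurface. According to Takagi's classification \cite{Ta73}, in the form given in \cite{Ki86}, the homogeneous hypersurfaces for $n>15$ are the tubes (i)--(iii). Conversely, homogeneous hypersurfaces have constant principal curvatures. This proves Theorem~\ref{main}.

\begin{thebibliography}{99}

\bibitem{BD06} J.~Berndt, J.~C.~D\'\i az-Ramos, Real hypersurfaces with constant principal curvatures in complex hyperbolic spaces, \emph{J. London Math. Soc.} \textbf{74} (2006), 778--798.

\bibitem{BD07} J.~Berndt, J.~C.~D\'\i az-Ramos, Real hypersurfaces with constant principal curvatures in the complex hyperbolic plane, \emph{Proc. Amer. Math. Soc.} \textbf{135} (2007), 3349--3357.

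\bibitem{Ca38} \'E.~Cartan, Familles de surfaces isoparam\'etriques dans les espaces \`a courbure constante, \emph{Ann. Mat. Pura Appl.} \textbf{17} (1938), 177--191.

\bibitem{DGK23} J.~DeVito, F.~Galaz-Garc\'\i a, M.~Kerin, Manifolds that admit a double disk-bundle decomposition, arXiv:2008.10278.

\bibitem{DD11} J.~C.~D\'\i az-Ramos, M.~Dom\'\i nguez-V\'azquez, Non-Hopf real hypersurfaces with constant principal curvatures in complex space forms, \emph{Indiana Univ. Math. J.} \textbf{60} (2011), 859--882.

\bibitem{GTY15} J.~Ge, Z.~Tang, W.~Yan, A filtration for isoparametric hypersurfaces in Riemannian manifolds, \emph{J. Math. Soc. Japan} \textbf{67} (2015), 1179--1212.

\bibitem{GH87} K.~Grove, S.~Halperin, Dupin hypersurfaces, group actions and the double mapping cylinder, \emph{J. Differential Geom.} \textbf{26} (1987), 429--459.

\bibitem{Jo68} F.~John, On quasi-isometric mappings, I, \emph{Comm. Pure Appl. Math.} \textbf{21} (1968), 77--110.

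\bibitem{Ki86} M.~Kimura, Real hypersurfaces and complex submanifolds in complex projective space, \emph{Trans. Amer. Math. Soc.} \textbf{296} (1986), 137--149.

\bibitem{Mu80} H.~F.~M\"unzner, Isoparametrische Hyperfl\"achen in Sph\"aren, I, II, \emph{Math. Ann.} \textbf{251} (1980), 57--71; \textbf{256} (1981), 215--232.

\bibitem{NR97} R.~Niebergall, P.~J.~Ryan, Real hypersurfaces in complex space forms, in: \emph{Tight and taut submanifolds}, MSRI Publ. \textbf{32}, Cambridge Univ. Press, 1997, 233--305.

\bibitem{Si68} J.~Simons, Minimal varieties in Riemannian manifolds, \emph{Ann. of Math.} \textbf{88} (1968), 62--105.

\bibitem{SX87} B.~Smyth, F.~Xavier, Efimov's theorem in dimension greater than two, \emph{Invent. Math.} \textbf{90} (1987), 443--450.

\bibitem{Ta73} R.~Takagi, On homogeneous real hypersurfaces in a complex projective space, \emph{Osaka J. Math.} \textbf{10} (1973), 495--506.

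\bibitem{Ta75} R.~Takagi, Real hypersurfaces in a complex projective space with constant principal curvatures, I, II, \emph{J. Math. Soc. Japan} \textbf{27} (1975), 43--53, 507--516.

\bibitem{Wa82} Q.~M.~Wang, Isoparametric hypersurfaces in complex projective spaces, in: \emph{Proceedings of the 1980 Beijing Symposium on Differential Geometry and Differential Equations}, Vol.~3, Science Press, 1982, 1509--1523.

\bibitem{Wa83} Q.~M.~Wang, Real hypersurfaces with constant principal curvatures in complex projective spaces, I, \emph{Sci. Sinica Ser. A} \textbf{26} (1983), 1017--1024.

\end{thebibliography}

\end{document}
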